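# An inverse theorem for the Szemerédi–Trotter bound

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that if $n$ points and $n$ lines in the real plane have $cn^{4/3}$ incidences, then after a projective transformation a positive proportion of the incidences lie in a lattice construction of size $O_c(n)$ over one of finitely many number fields. We deduce that forbidding a fixed configuration forces $o(n^{4/3})$ incidences if and only if the configuration is realizable over $\mathbb Q$.

## 1. Introduction

By the Szemerédi–Trotter theorem [ST], $n$ points and $n$ lines in the real plane have $O(n^{4/3})$ incidences. The inverse problem asks which arrangements attain this bound up to a constant factor. They are widely believed to have a lattice structure (see [MS]). The known examples are the integer grids of Erdős, Elekes and Sheffer–Silier [SS], and their analogues over number fields, due to Guth–Silier [GS] and Currier [C].

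For general extremal arrangements, the strongest results were the following.

- Solymosi [S1] found any fixed number of points in general position that are pairwise joined by lines of the arrangement. Mirzaei and Suk [MS] found natural grids.
- Katz and Silier [KS] obtained a description by about $n^{1/3}$ parameters.
- Currier, Solymosi and Yu [CSY] showed that, given the incidence graph, a positive proportion of the arrangement has boundedly many degrees of freedom.

None of these gives arithmetic structure. The case in which the point set is assumed to be a lattice was settled in [DSS].

We solve the inverse problem. For a number field $F\subset\mathbb R$ of degree $d$, put
$$\mathcal O_F(X)=\{\alpha\in\mathcal O_F:\ |\sigma\alpha|\le X^{1/d}\text{ for all }\sigma:F\to\mathbb C\}.$$
Let $t_1t_2t_3=1$ and $1/M\le t_i\le M$. The *standard arrangement* $\Sigma(F,M,t)$ consists of

- the points $[x_1:x_2:x_3]$ with $x_i\in\mathcal O_F(Mt_i)$, and
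- the lines $\sum\ell_ix_i=0$ with $\ell_i\in\mathcal O_F(M/t_i)$.

It has $O_F(M^3)$ points and lines. For $F=\mathbb Q$, the choices $t=(M^{-1},1,M)$ and $t=(M^{-1},M^{1/2},M^{1/2})$ give essentially the examples of Elekes and Erdős.

**Theorem 1.** *For every $c>0$ there are a constant $C$ and a finite set $\mathcal F$ of real number fields with the following property. Suppose at most $n$ points and at most $n$ lines in the real plane have at least $cn^{4/3}$ incidences. Then, after a projective transformation, at least $n^{4/3}/C$ of these incidences belong to a standard arrangement $\Sigma(F,Cn^{1/3},t)$ with $F\in\mathcal F$.*

By iteration, all but $\varepsilon n^{4/3}$ incidences of any arrangement are covered by $O_\varepsilon(1)$ projective images of standard arrangements of size $O_\varepsilon(n)$.

Solymosi conjectured that forbidding any fixed configuration forces $o(n^{4/3})$ incidences (see [MS]). Balko and Frankl [BF] and Solymosi [S2] disproved this using configurations with no rational realization. Balko and Frankl asked for which configurations it does hold. The question was open even for the $k$-fan with $k=3$ [BF, SuT]. (A $k$-fan consists of $k$ collinear points, each joined to one further point.) We give the complete answer. Two configurations are isomorphic if their incidence graphs are.

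**Theorem 2.** *Let $\mathcal C$ be a finite configuration of points and lines. The maximum number of incidences between $n$ points and $n$ lines in the real plane with no subconfiguration isomorphic to $\mathcal C$ is $o(n^{4/3})$ if and only if $\mathcal C$ is isomorphic to a configuration with rational coordinates.*

In particular the $k$-fan conjecture holds, and large extremal arrangements contain Pappus and Desargues configurations. Our constants are ineffective, and we obtain no power saving in Theorem 2.

**Outline.** Sections 3–5 show that a positive proportion of an extremal arrangement is defined over a bounded number field, with a weak bound on heights. Section 6 reduces modulo a prime of norm about $n^{1/3}$. This cuts the arrangement into bounded blocks of finitely many projective types. Excess height can then arise only from blocks that degenerate at other places. Sections 7 and 8 bound this degeneration by a small multiple of the excess itself, plus a constant. So the excess is bounded.

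Section 3 builds on the partitioning in [S1] and the generation process in [CSY]. Section 4 adapts an argument of Bourgain, Katz and Tao [BKT]. Section 8 uses the idea of Gallagher's larger sieve [G].

## 2. Conventions and tools

We write $\lesssim,\asymp$ for bounds up to constant factors. We write $\lessapprox,\approx$ for bounds up to factors $N^{o(1)}$, along a sequence with $N\to\infty$. Statements are freely dualized.

A *flag* is an incident point–line pair $(x,\ell)$. From now on a *configuration* is a finite set $E$ of flags, viewed as a bipartite graph. A real configuration is *$c$-extremal of order $N$* if it has at most $N^3$ points, at most $N^3$ lines and at least $cN^4$ flags.

Over $\mathbb R$, and hence over an ultrapower ${}^*\mathbb R$, a configuration with $m$ points and $m'$ lines satisfies
$$|E|\lesssim (mm')^{2/3}+m+m'.\tag{1}$$
For $D,D'$ larger than an absolute constant, this has two consequences.

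**(a)** The points of degree at least $D$ carry $\lesssim m'^2/D^2+m'$ flags.

**(b)** If $E\neq\emptyset$, all points have degree at least $D$ and all lines have degree at least $D'$, then $m\gtrsim DD'^2$ and $|E|\gtrsim(DD')^2$.

The nontrivial singular values of the incidence matrix of $\mathbb P^2(\mathbb F_q)$ equal $\sqrt q$ (see [V]). So for a real function $f$ on points, a set $A$ of points and a set $B$ of lines,
$$\sum_b\Big(\sum_{a\in b}f(a)-\tfrac{q+1}{q^2+q+1}\sum_a f(a)\Big)^2\le q\sum_a f(a)^2,\qquad I(A,B)\le\frac{|A||B|}q+\sqrt{q|A||B|}.\tag{2}$$

Given partitions of $E$, each with a threshold, *pruning* repeatedly deletes any part whose size has fallen below its threshold. Each partition costs at most its threshold times its number of parts. For boundedly many partitions, dyadic pigeonholing followed by pruning leaves $\gtrapprox|E|$ flags on which the nonempty parts of each partition have equal sizes up to $N^{o(1)}$. We call this *uniformizing*.

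## 3. Generation from a bounded part

Fix $c$, and let $R$ be a large constant. Put $R_j=\min(R^{1.1^j},N)$, and let $J=O(\log\log N)$ be the first index with $R_J=N$.

**Lemma 3.** *A $c$-extremal configuration of large order $N$ contains nonempty configurations $E_0\subset\dots\subset E_J$ such that $E_j$ has $O(R_j^3)$ vertices and minimum degree $\gtrsim2^{-j}R_j$. Moreover, $E_J$ has minimum degree $\gtrsim N$. The implied constants do not depend on $R$.*

*Proof.* Work in an affine plane with no vertical lines. The cutting lemma [M, Chapter 4] says that, given $m$ lines and $r\ge 1$, the plane splits into $O(r^2)$ relatively open convex cells, each crossed by at most $m/r$ of the lines.

For $j<J$ apply it with $r=N/R_j$. Subdivide so that each of the $O(r^2)$ cells has at most $N^3/r^2$ points. Delete the flags at zero-dimensional cells. By (1) there are $O(N^{10/3})$ of these.

Within each remaining cell, dualize and cut again with parameter $r$. After subdividing, each dual cell involves $O(R_j^3)$ points and lines. By (1), deleting the flags at zero-dimensional dual cells costs $O(r^2N^2+N^3)$ in total. Summed over $j$, the losses are $O(N^4/R^2)+o(N^4)$.

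We obtain partitions $\Pi_j$ of the remaining flags, each with $O(N^4/R_j)$ incident (vertex, part) pairs. By convexity, $\Pi_j$ cuts the flags at each vertex into intervals. So the common refinement $\Pi_j'$ of $\Pi_j,\dots,\Pi_{J-1}$ has $O(\sum_{i\ge j}N^4/R_i)=O(N^4/R_j)$ such pairs.

Prune these pairs at threshold $\theta2^{-j}R_j$, and the vertices at threshold $\theta N$. For small $\theta=\theta(c)$, a nonempty configuration $E_J$ survives. Fix one of its flags, and let $E_j$ be the surviving part of $\Pi_j'$ containing it. ∎

A *round* replaces a set $W$ of vertices on one side by the set $W'$ of vertices with at least two neighbours in $W$. Each new coordinate vector is a cross product of two old ones.

**Lemma 4.**

1. *In a configuration with $O(N^3)$ vertices and minimum degree $\gtrsim N$, any $N^{2.9}$ vertices on one side generate $\gtrsim N^4$ flags in $O(\log\log N)$ rounds.*
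2. *In Lemma 3, let $i\le j$. Any $R_i^{2.9}$ vertices on one side of $E_i$ generate $\gtrsim2^{-4j}R_j^4$ flags of $E_j$ in $O(j+1)$ rounds. For $j=J$ they generate $\gtrsim N^4$ flags.*

*Proof.* Let the minimum degree be $D$, and suppose $D|W|$ exceeds a large multiple of the number of vertices. Then at least $D|W|/2$ flags join $W$ to $W'$, and (1) gives $|W'|\gtrsim(D^3|W|)^{1/2}$. After $O(\log\log D)$ rounds we reach $\gtrsim D^3$ vertices and $\gtrsim D^4$ flags. This proves part 1, and part 2 when $i=j$.

Since $R_i^{2.9}\ge R_{i+1}^{2.63}$, two rounds in $E_{i+1}$ produce $\gtrsim2^{-3i}R_{i+1}^{2.9075}$ vertices. For large $R$ this exceeds $R_{i+1}^{2.9}$, so part 2 follows by induction. ∎

## 4. Planes over finite rings

Let $\mathcal R$ be a finite commutative ring with at most two maximal ideals. Points and lines of $\mathbb P^2(\mathcal R)$ are unimodular vectors up to units. Two points, or two lines, are *separated* if they differ modulo every maximal ideal. Separated points lie on a unique line. In this section $\lessapprox$ hides factors $r^{o(1)}$, where $r\to\infty$.

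We use two known results.

- **Balog–Szemerédi–Gowers** (see [TV, §§2.5, 6.4]). Suppose $u$, $w$ and $u+w$ each take $\lessapprox r$ values on a set of $\gtrapprox r^2$ pairs $(u,w)$. Then $\gtrapprox r^2$ of the pairs lie in a translate of $H\times H$, where $0\in H=-H$, $|H|\lessapprox r$, and $H+H$ is covered by $\lessapprox1$ translates of $H$.
- **Tao's inhomogeneous sum-product theorem** [T]. Let $\Xi$ be a set of $\approx r$ units with $|\Xi+\Xi\Xi|\lessapprox r$. Then either $\Xi-\Xi$ contains $\gtrapprox r$ zero divisors, or $\Xi$ lies in a subring of size $\lessapprox r$.

**Lemma 5.** *Fix $\eta>0$. Let $\Gamma$ consist of $\gtrapprox r^3$ flags of $\mathbb P^2(\mathcal R)$ on $\lessapprox r^2$ vertices. Suppose at most $r^{4-\eta}$ paths of length two have non-separated ends. Then there is a subring $S\ni1$ with $|S|\lessapprox r$ such that an element of $GL_3(\mathcal R)$ maps $\gtrapprox r^2$ points of $\Gamma$ into $\mathbb P^2(S)$.*

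*Proof.* After deleting $O(r^{3-\eta/2})$ flags, no vertex has more than $r^{1-\eta/2}$ neighbours in one class modulo a maximal ideal. Prune to minimum degree $\gtrapprox r$. A path of length two with separated ends is determined by its ends, so all degrees are $\approx r$.

Send a line $\ell_\infty$ of $\Gamma$ to infinity. For each neighbour $z$ of $\ell_\infty$, let $X_z$ be the set of ends $x$ of paths $z,\ell,x$ with $\ell$ separated from $\ell_\infty$ and $x$ separated from $z$. Then $X_z\subset\mathcal R^2$ has $\gtrapprox r^2$ points and is covered by $\lessapprox r$ lines of direction $z$.

By averaging, $\gtrapprox r^2$ points each lie in $\gtrapprox r$ of the sets $X_z$. Averaging again, $\gtrapprox r^2$ of these points lie in $X_{z_1}\cap X_{z_2}\cap X_{z_3}$ for some pairwise separated $z_i$. Choose coordinates in which the three corresponding projections are $u$, $w$ and $u+w$. After a translation, a set $X$ of $\gtrapprox r^2$ of these points lies in $H\times H$, with $H$ as above.

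For $\gtrapprox r$ directions $z$ separated from $z_1$ and $z_2$ we have $|X\cap X_z|\gtrapprox r^2$. Their projections are $u+\xi w$, where $\xi$ ranges over a set $\Xi$ of $\approx r$ units. For each $\xi\in\Xi$, some line $u+\xi w=\text{const}$ contains $\gtrapprox r$ points of $X$. Their second coordinates form a set $W\subset H$ with $\xi(W-W)\subset H+H$. Ruzsa's covering lemma covers $H$ by $\lessapprox1$ translates of $W-W$. Thus $\xi H$ is covered by $\lessapprox1$ translates of $H$. The same follows for $\zeta H$ whenever
$$\zeta\in\Theta:=(\Xi+\Xi\Xi)\cup(\Xi+\Xi-\Xi).$$

Let $W_0$ be the set of second coordinates of $X$. It has $\approx r$ elements, with at most $r^{1-\eta/2}$ in any residue class. So for each $\zeta\in\Theta$ there are $\gtrapprox r^2$ pairs $w,w'\in W_0$ such that $w-w'$ is a unit and $\zeta(w-w')\in H+H$. The pair and the product determine $\zeta$. Hence $|\Theta|\lessapprox r$.

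For a maximal ideal $\mathfrak n$ we have
$$|\Xi+\Xi-\Xi|\ge|\Xi\bmod\mathfrak n|\cdot|(\Xi-\Xi)\cap\mathfrak n|,\qquad|\Xi\bmod\mathfrak n|\gtrapprox r^{\eta/2}.$$
This excludes the first alternative in Tao's theorem. So $\Xi$ lies in a subring $S$ of size $\lessapprox r$. It contains $1$ because it is finite and contains a unit.

Averaging the pair count over $\zeta\in\Xi$ gives a unit $\delta$ with $|S\delta\cap(H+H)|\gtrapprox r$. As $|H+H+H|\lessapprox r$, the set $H$ meets $\lessapprox1$ cosets of $S\delta$. Hence a translate of $(S\delta)^2$ contains $\gtrapprox r^2$ points of $X$. ∎

## 5. Extremal configurations are algebraic

Let $F=\mathbb Q(y_1,\dots,y_s,\theta)$ be a fixed finitely generated subfield of ${}^*\mathbb R$. Here the $y_i$ are algebraically independent and $\theta$ is integral over $\mathbb Z[y]$. Put $\mathcal O=\mathbb Z[y,\theta]$.

Write elements of $\mathcal O$ in the power basis of $\theta$. The *size* of an element is the maximum of $1$, the degrees of its coefficient polynomials, and the logarithms of their $\ell^1$ norms. A sum or product has size at most a constant times the larger of the two sizes.

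A sequence of configurations is *tame over $F$* if it has $\lessapprox N^3$ vertices, $\gtrapprox N^4$ flags, and homogeneous coordinates in $\mathcal O$ of size $N^{o(1)}$. For a number field, the last condition says that the logarithmic Weil heights are $N^{o(1)}$.

Given a maximal ideal $\mathfrak m$, write $(a,b)$ for the residue of a flag $(x,\ell)$. A *fibre* is the set of flags with given $(\ell,a)$, or with given $(x,b)$.

For five points in general position, let $[\xi:\zeta:1]$ be the fifth point in the projective frame formed by the first four. If $s\ge1$, call the tuple *generic* when $\xi$ or $\zeta$ is transcendental. If $s=0$, call it *generic* when $\mathbb Q(\xi,\zeta)=F$.

**Lemma 6.** *Let $E$ be tame and $N^{1/10}\le Q\le N$. There is a maximal ideal $\mathfrak m$, not containing the discriminant of $\theta$, whose residue field has prime order $q\in[Q,2Q]$, such that the following hold after deleting $o(|E|)$ flags.*

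1. *All coordinate vectors are nonzero modulo $\mathfrak m$. Degrees are $\approx N$, fibres have $\lessapprox N/q$ flags, and residue classes have $\lessapprox N^3/q^2$ vertices.*
2. *With $\lessapprox N^{15}/q$ exceptions, every five-tuple of points is in general position modulo $\mathfrak m$ and, if generic, has the following property. For $s\ge1$, some $\partial\xi/\partial y_i$ or $\partial\zeta/\partial y_i$ is a unit at $\mathfrak m$. For $s=0$, we have $\mathcal O_F\subset\mathbb Z_{(q)}[\xi,\zeta]$.*

*Proof.* By the Lang–Weil estimate and the prime ideal theorem there are $\asymp Q^{s+1}/\log Q$ candidates for $\mathfrak m$. Choose one at random.

A nonzero element of size $N^{o(1)}$ lies in $\mathfrak m$ with probability $\lessapprox1/Q$. Indeed, its norm in $\mathbb Z[y]$ vanishes identically modulo only $N^{o(1)}$ primes. Modulo any other prime $q$, the norm vanishes on a proportion $\lessapprox1/q$ of $\mathbb F_q^s$.

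By (a) we may assume that all degrees are $\lessapprox N$. The expected number of paths of length two with congruent ends is then $\lessapprox N^5/Q$. So, with probability $1-o(1)$, we can delete all vertices with zero reduction and all fibres larger than $N^{1+o(1)}/q$ at negligible cost. Then prune to minimum degree $\gtrapprox N$.

Let $\pi$ be the distribution of the residue of a random flag. We have $\pi(a,b)\le\delta\min(\pi(a),\pi(b))$ with $\delta\approx1/q$. Two distinct residue points lie on one residue line, so
$$\pi(a)=\sum_{a',b}\frac{\pi(a',b)\pi(a,b)}{\pi(b)}\le\delta\pi(a)+\delta^2.$$
This proves part 1. It also shows that a residue line holds $\lessapprox N^3/q$ points, which gives the assertion about general position.

Consider a generic tuple. For $s\ge1$, apply the probability bound to the numerator and denominator of a nonzero derivative. For $s=0$, some $\xi+j\zeta$ with $j=O(1)$ generates $F$. Multiply it by an integer of size $N^{o(1)}$ to make it integral, and apply the probability bound to its discriminant. Markov's inequality finishes the proof. ∎

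**Blocks.** For each residue point $a$ fix a lift $x_0\in\mathcal O_{\mathfrak m}^3$. For each $b\ni a$ fix a lift $\ell_0$ with $\ell_0\cdot x_0=0$. Scale the points over $a$ so that $x\equiv x_0$ modulo $\mathfrak m$, and put
$$z_b(x)=\ell_0\cdot x\in\mathfrak m/\mathfrak m^2.$$
Linear algebra over $\mathbb F_q$ gives:

**(B1)** The projective class of $x$ modulo $\mathfrak m^2$ determines all the values $z_b(x)$, and is determined by $a$ and any two of them.

A *block* is the set of flags with given $(a,b,z_b(x))$. For a flag over $(a,b)$, scaled so that $\ell\equiv\ell_0$, we have $(\ell-\ell_0)\cdot(x-x_0)\in\mathfrak m^2$. Thus $z_b(x)=-\ell\cdot x_0$, which depends only on $\ell$ and $a$. Therefore:

**(B2)** Every fibre lies in a single block.

**Proposition 7.** *If $E$ is tame over $F$, an element of $GL_3(F)$ maps $\gtrapprox N^3$ of its points to points with algebraic coordinates.*

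*Proof.* Assume $s\ge1$ and apply Lemma 6 with $Q=N^{1/10}$. Bars denote reduction modulo $\mathfrak m^2$. Uniformize with respect to all combinations of $x,\ell,a,b,\bar x,\bar\ell$ and the block. Degrees are now $\approx N$, fibres have size $\approx N/q$, and $\approx q^3$ pairs $(a,b)$ occur. Let $\Gamma$ be the image configuration over $\mathcal O/\mathfrak m^2$, with point set $X$ and line set $Y$.

By (B2) and (b), each block has $\gtrapprox(N/q)^4$ flags. So there are $\lessapprox q$ blocks over each $(a,b)$, and $\lessapprox q^2$ over each $a$. Each $\bar x$ occurs in blocks with $\gtrapprox q$ different values of $b$, and by (B1) any two of these blocks determine it. Hence $\lessapprox q^2$ points of $X$ lie over each $a$. Thus $|X|\lessapprox q^4$, and dually $|Y|\lessapprox q^4$.

Suppose each line of $E$ meets $\approx r$ classes $\bar x$, and each point meets $\approx r'$ classes $\bar\ell$. Note that $r,r'\lessapprox N^{0.4}$. Applying (b) to the flags with a given $\bar x$ gives $N^3/|X|\gtrapprox N(N/r)^2$. So $|X|\lessapprox r^2$, and dually $|Y|\lessapprox r'^2$.

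The two degrees of $\Gamma$ satisfy $\rho\gtrapprox r$ and $\rho'\gtrapprox r'$. By uniformity, a residue class modulo $\mathfrak m$ holds a proportion $\lessapprox1/q$ of the neighbours of any vertex of $\Gamma$. Counting paths with separated ends gives $\rho\rho'\lessapprox\min(|X|,|Y|)$. Consequently
$$\rho\approx\rho'\approx r'\approx r,\qquad|X|\approx|Y|\approx r^2,\qquad q\lessapprox r\lessapprox q^2.$$

Only $\lessapprox r^4/q$ paths have non-separated ends, so Lemma 5 gives a subring $S\ni1$ of size $\lessapprox q^2$. The ring $\mathcal O$ is étale over $\mathbb Z[y]$ at $\mathfrak m$, so $q\notin\mathfrak m^2$. Since $|S|$ is a power of $q$, it follows that $S=\mathbb Z/q^2$.

Thus $\gtrapprox N^3$ points of $E$ reduce into a projective image of $\mathbb P^2(\mathbb Z/q^2)$. For five of them in general position modulo $\mathfrak m$, we have $\xi,\zeta\in\mathbb Z+\mathfrak m^2\mathcal O_{\mathfrak m}$. All partial derivatives of $\xi$ and $\zeta$ then vanish modulo $\mathfrak m$. By Lemma 6, almost all these tuples are non-generic. Fix the first four points by averaging. ∎

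**Theorem 8.** *For each $c>0$ there are $C$ and finitely many real number fields with the following property. Every $c$-extremal configuration of order $N\ge C$ contains $N^4/C$ flags which, after a projective transformation, have coordinates of size at most $(\log N)^C$ in one of these fields.*

*Proof.* There are countably many number fields. So it suffices to show that every sequence of $c$-extremal configurations with $N\to\infty$ has a subsequence satisfying the conclusion with one field and one constant.

Apply Lemma 3 and take ultraproducts. For each fixed $j$ we get a finite configuration $E_j^*$ over ${}^*\mathbb R$. These are nested and satisfy the same bounds. Let $F$ be generated by the coordinates of $E_0^*$, which has $\gtrsim R^3$ points by (b). By Lemma 4, these points generate $R_j^{4-o(1)}$ flags of $E_j^*$, with coordinates of size $e^{O(j)}=R_j^{o(1)}$ as $j\to\infty$. This is a tame sequence over $F$.

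By Proposition 7, for some fixed $j$ a projective transformation maps $R_j^{2.9}$ points of $E_j^*$ to algebraic points. These lie over a fixed real number field. By Łoś's theorem, along a subsequence the corresponding points of $E_j$ can be mapped to the same algebraic points. By Lemma 4 they generate $\gtrsim N^4$ flags in $O(\log\log N)$ rounds, with coordinates of size $(\log N)^{O(1)}$. ∎

## 6. Reduction modulo a prime of norm about $N$

In Sections 6–8 we fix a sequence of $c$-extremal configurations with $N\to\infty$. We may pass to subsequences, apply projective transformations, and pass to subconfigurations with $\gtrsim N^4$ flags. By Theorem 8 we can make the sequence tame over a real number field $F$. Do this with $d=[F:\mathbb Q]$ as small as possible. Part 1 of Lemma 4 then gives:

**(M)** Along no subsequence does a subconfiguration of minimum degree $\gtrsim N$ have $\gtrapprox N^3$ points that are defined over a proper subfield of $F$, in a frame formed by four of its points.

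Let $k$ be a large constant, to be fixed last. **Implied constants may depend on the sequence and on $F$, but not on $k$ unless indicated.** Apply Lemma 6 with $Q=N/k$, and write $\mathfrak p$ for the resulting prime. It is unramified, of prime norm $q\asymp N/k$.

Call a configuration with $\gtrsim N^4$ flags *regular* if

- all degrees are $\asymp N$,
- all nonempty fibres have $\asymp k$ flags, and
- all occupied residue classes have $\asymp k^2N$ vertices.

Each occupied class then has $\asymp kN^2$ neighbours. By pruning, any $\gtrsim N^4$ flags of a regular configuration contain a regular configuration. We now pass to subconfigurations in five steps.

### Step 1: regularity

Use (a) and pruning to make all degrees $\asymp N$. Let $n_a$ count the lines whose residue passes through $a$. By (2) and Lemma 6,
$$\sum_{a:\,n_a>2N^3/q}n_a^2\lessapprox N^6/q.$$
By (a), the class $a$ carries $\lesssim n_a^2/N^2+n_a$ flags. So the classes with $n_a>2N^3/q$ carry $o(N^4)$ flags in total, and we delete them. Every other class has $O(k^2N)$ points.

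By the dual of (a), applied in each class, the fibres $(\ell,a)$ larger than $Kk$ carry $O(N^4/K^2+N^3)$ flags. Delete them, for a large constant $K$. Argue dually and prune. The result is regular.

### Step 2: classes modulo $\mathfrak p^2$ have $O(k^3)$ vertices

Let $U$ be the set of points in one class modulo $\mathfrak p^2$, lying over $a$. By (B1), a point over $a$ outside $U$ is joined to $U$ by lines of only one residue, hence by $O(k)$ lines. So the fibres $(\ell,a)$ that meet $U$ and have at least half their points outside $U$ carry $O(k^3N)$ flags in total.

The set $U$ carries $\asymp|U|N$ flags. Thus either $|U|\lesssim k^3$, or half of these flags lie on lines with $\gtrsim k$ points of $U$. In the second case the dual of (a) gives $|U|\gtrsim k^2N$, and we call $U$ large.

Suppose that, along a subsequence, large classes carry half of all flags. Take a regular subconfiguration of those flags and reduce it modulo $\mathfrak p^2$. There are $O(1)$ image points over each $a$. Each image line over $b$ contains $\gtrsim q$ of the $O(q)$ image points whose residue lies on $b$, and two such lines share $O(1)$ of them. So there are $O(1)$ image lines over each $b$. There are $\gtrsim q^3$ image flags, since each pair $(a,b)$ carries $O(k^3N)$ flags. Lemma 5 now gives a subring of $\mathbb Z/q^2$ that contains $1$ and has size $\lessapprox q$. This is absurd.

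We may therefore delete the large classes, prune, and do the same for lines.

### Step 3: blocks have finitely many types

Each point lies in $\asymp q$ blocks. By (B1), two of these blocks share only points congruent to it modulo $\mathfrak p^2$. Their average number of points is therefore $O(k^2N/q+k^3)=O(k^3)$. So $\gtrsim N^4$ flags lie in blocks with $O(k^3)$ points.

By (B2), all degrees in such a block are $\asymp k$. It has $O(k^3)$ lines and, by (b), $\gtrsim k^4$ flags. Apply Theorem 8 to each of these blocks, with order $\asymp k$, and keep only the flags that it provides.

What remains of a block contains a projective frame, since otherwise it would have $O(k^3)$ flags. Normalizing that frame shows that it is the image under $GL_3(F)$ of one of $O_k(1)$ fixed configurations over $F$. We call these, and their subconfigurations, the *models*. Prune to restore regularity.

### Step 4: expansion inside classes

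For each occupied $a$ we find a set $X_a$ of $\asymp k^2N$ points over $a$ such that, for every set $Z$ of points,
$$\min(|X_a\cap Z|,|X_a\setminus Z|)\lesssim\frac1N\sum_f\min(|f\cap Z|,|f\setminus Z|).\tag{3}$$
Here $f$ runs over the $O(kN^2)$ current fibres $(\ell,a)$, viewed as sets of points.

Among the flags with point over $a$, give each point weight $1/(k^2N)$, each line weight $1/(kN^2)$ and each flag weight $1/(k^2N^2)$. Choose a subgraph maximizing $\rho=e/(w+w^2)$, where $e$ is its flag weight and $w$ its vertex weight. Let $X_a$ be its point set.

Comparison with the whole graph gives $\rho\gtrsim1$, while (1) gives $e\lesssim w^{4/3}+w/k$. Hence $w,e\gtrsim1$ and $|X_a|\asymp k^2N$. By maximality, any split of the vertices into parts of weights $w_1,w_2$ cuts flags of weight at least $2\rho w_1w_2$. Split the points according to $Z$, and put each line with the majority of its fibre. This gives (3).

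Keep the flags with point in $\bigcup X_a$ and prune. Then construct sets $Y_b$ of lines dually. The sets $X_a,Y_b$, and the fibres appearing in (3) and its dual, are not altered by later deletions.

### Step 5: a robust residue graph

Join $a$ to $b$ in a graph $G$ if at least $\theta k^3N$ flags join $X_a$ to $Y_b$, where $\theta>0$ is a small constant. No pair carries more than $O(k^3N)$ flags. So $G$ has density at least $8\gamma/q$ between the points and lines of $\mathbb P^2(\mathbb F_q)$, for some constant $\gamma>0$. Put $\varepsilon=\gamma^2/10$. There are sets $A,B$ of $\asymp q^2$ residue points and lines such that:

**(G1)** Each $a\in A$ has at least $\gamma|B|/q$ neighbours in $B$, and dually.

**(G2)** Any subsets of $A$ and $B$ of relative size at least $\varepsilon$ span an edge.

To find them, start with all residue points and lines. If two subsets of relative size $\varepsilon/2$ span less than half the current density, then one of the three complementary rectangles has density larger by a factor $1+\Omega(\varepsilon^2)$. Pass to that rectangle. By (2), this stops after boundedly many steps.

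Then repeatedly delete vertices whose degree is below a quarter of the average degree at the stopping time. By the stopping condition, less than an $\varepsilon/2$ proportion of either side is deleted. This gives (G1) and (G2). From now on $G$ denotes the graph between $A$ and $B$.

## 7. No collapse at other places

For a finite place $v$ of $F$ with residue field of order $q_v$, put $|\alpha|_v=q_v^{-\operatorname{ord}_v\alpha}$. Count each embedding $F\to\mathbb C$ as an infinite place, with the usual absolute value. The product formula holds.

A *norm* on $F_v^3$ is the maximum norm in some basis if $v$ is finite, and a Euclidean or Hermitian norm otherwise. Conjugate embeddings get conjugate norms, and lines carry the dual norm. Put
$$d_v(x,x')=\frac{\|x\wedge x'\|_v}{\|x\|_v\|x'\|_v},\qquad d_v(x,\ell)=\frac{|\ell\cdot x|_v}{\|x\|_v\|\ell\|_v},\qquad\lambda_v=-\log d_v\ge0,$$
and define $d_v(\ell,\ell')$ dually. These are the usual projective distances. If $x,x_1\in\ell_1$ and $x\in\ell_2$, the vector triple product formula gives
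$$d_v(x_1,\ell_2)=d_v(x_1,x)\,d_v(\ell_1,\ell_2).\tag{4}$$

Let $\mu$ be the distribution of a uniform point of $X_a$, for uniform $a\in A$. Define $\nu$ dually. By (1), independent $x\sim\mu$ and $\ell\sim\nu$ are incident with probability $o(1)$. For each $v\ne\mathfrak p$, choose the norm so that
$$\Phi_v=\mathbb E\,[\lambda_v(x,\ell)\mid x\notin\ell]$$
is within $1$ of its infimum. For all but finitely many $v$ the standard norm gives $\Phi_v=0$, and we use it there. We also use the standard norm at $\mathfrak p$.

**Proposition 9.** *There is $r_0>0$, depending on $k$ but not on $N$, such that the following holds for large $N$. For every $v\ne\mathfrak p$ and every $a\in A$, each $d_v$-ball of radius $r_0$ contains $O(kN)$ points of $X_a$. The dual statement also holds.*

*Proof.* Take any sequence of places $v=v(N)\ne\mathfrak p$ and pass to an ultraproduct. Identify each normed space with the standard $F_v^3$. Say that points, or lines, at infinitesimal distance have the same *shadow*. Shadows form a projective plane. There are two cases.

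- **Case I:** $q_v\to\infty$. The shadow is the reduction modulo $v$, an internal map.
- **Case II:** $v$ is fixed. The shadow is the standard part in the compact plane $\mathbb P^2(F_v)$, a Loeb measurable map.

Proportions below are Loeb measures. Our counting inequalities extend to measurable sets by internal approximation. In both cases, if every shadow has mass at most $\alpha>0$, then the shadows can be split into finitely many measurable *groups* of mass at most $2\alpha$. In Case I this is done greedily, and in Case II by compactness.

**A dichotomy.** Suppose a fibre has four distinct points such that $x_1,x_2$ have shadow $o$ and $x_3,x_4$ do not. Then
$$\frac{d_v(x_1,x_2)\,d_v(x_3,x_4)}{d_v(x_1,x_3)\,d_v(x_2,x_4)}$$
is infinitesimal. But it is the absolute value of a cross-ratio in a model. These cross-ratios form a fixed finite subset of $F^\times$, so their absolute values are bounded below uniformly in $v$. Hence each shadow accounts for at most one point of a fibre, or for all but at most one.

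The same is true of the points with shadow on a given shadow line, because two distinct shadow lines meet once. By (3), *the points with a given shadow, or with shadow on a given shadow line, form a proportion $O(1/k)$ or $1-O(1/k)$ of each $X_a$.* The dual holds for each $Y_b$.

Say that $a$ *collapses to $o$* if more than half of $X_a$ has shadow $o$. Let $A_o$ be the set of such $a$, and define collapse of $b$ dually. By the dichotomy, it suffices to show that no vertex of $G$ collapses. Each claim below holds together with its dual.

**Claim 1.** *If $a\in A_o$ and $ab\in G$, then a proportion $1-O(1/k)$ of $Y_b$ has shadow through $o$.*

There are $\gtrsim k^3N$ flags between $X_a$ and $Y_b$. The $O(kN)$ exceptional points of $X_a$ carry $O(k^2N)$ of them. The remaining flags involve $\gtrsim k^2N$ lines, and the dichotomy applies.

**Claim 2.** *Each $A_o$ has relative size at most $2\varepsilon$ in $A$.*

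Otherwise (G2) and Claim 1 give
$$\mu(\text{shadow }o)+\nu(\text{shadow through }o)>1+\varepsilon/2.$$
Take an orthonormal basis whose first vector has shadow $o$, and multiply the lengths of the other two vectors by $\rho$. Use $\rho=q_v$ in Case I, and a large constant in the value group in Case II.

Up to $O(1)$, the quantity $\log\|x\|$ is unchanged if $x$ has shadow $o$, and otherwise it rises by at most $\log\rho$. The quantity $\log\|\ell\|$ never rises, and it falls by $\log\rho-O(1)$ if the shadow of $\ell$ passes through $o$. So $\Phi_v$ falls by more than $1$, a contradiction.

Call a vertex *concentrated* if more than half of its neighbours collapse to one shadow.

**Claim 3.** *The concentrated vertices lie in a null set.*

By Claim 2, group the sets $A_o$ into finitely many sets of relative size at most $4\varepsilon<\gamma/2$. By (G1), a concentrated $b$ contains at least $\gamma|A|/(2q)$ points of one of these sets. By (2), this holds for only $O(q)$ lines $b$.

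**Claim 4.** *If $b$ is not concentrated and has a neighbour in $A_o$, then $b$ collapses to a line through $o$.*

At least half the neighbours of $b$ are outside $A_o$. By the dichotomy and Claim 1, there are $\gtrsim k^2N^2$ flags $(x,\ell)$ such that $\ell\in Y_b$ has shadow through $o$ and $x$ does not have shadow $o$. On these flags the shadow of $x$ determines the shadow of $\ell$.

If $b$ does not collapse, group the shadows so as to split $Y_b$ into sets $Y_i$ of size $O(kN)$. The corresponding point sets are disjoint, with sizes $m_i$ summing to $O(kN^2)$. By (1) and Hölder's inequality, the number of our flags is
$$\lesssim\Big(\sum|Y_i|^2\Big)^{1/3}\Big(\sum m_i\Big)^{2/3}+kN^2\lesssim k^{5/3}N^2.$$
This is a contradiction for large $k$. So $b$ collapses, and by Claim 1 its shadow passes through $o$.

**Claim 5.** *No $A_o$ contains an internal set of $q^{3/2}$ elements.*

By (G1) and (2), the neighbourhood $B'$ of such a set would have relative size at least $\gamma$. Measure edge counts in units of $|A||B|/q$. Then $B'$ carries at least $\gamma^2$ units. By Claims 3 and 4, for almost all these edges $ab$, the vertex $b$ collapses to a line through $o$, and $a$ collapses to a point of that line.

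By (2), at most $2\varepsilon$ units have $a\in A_o$. For the rest, group the shadow lines through $o$ so that each group accounts for at most a proportion $4\varepsilon$ of $B$. Different groups correspond to disjoint subsets of $A\setminus A_o$. So (2) bounds the remaining edges by $4\varepsilon$ units. This contradicts $6\varepsilon<\gamma^2$.

**Conclusion.** Suppose some vertex collapses. By Claim 4, each neighbour of a collapsing vertex either collapses or is concentrated. Also, the neighbours of a vertex have neighbourhoods that are disjoint apart from that vertex.

If half the neighbours of some collapsing vertex fail to collapse, then their neighbourhoods contain $\gtrsim q^2$ collapsing vertices. Otherwise two steps from a collapsing vertex again reach $\gtrsim q^2$ collapsing vertices. By Claims 3 and 4, there are therefore $\gtrsim q^3$ edges whose ends collapse to incident shadows.

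In Case II, take an internal set of $\gtrsim q^2$ collapsing vertices $a$. By overspill, there is one infinitesimal radius such that each of these $X_a$ has half its points in a ball of that radius. Cover the plane by $q^{1/4}$ balls of infinitesimal radius. Pigeonholing the centres contradicts Claim 5.

In Case I, pair each collapsing vertex with its shadow. This gives $\gtrsim q^3$ flags on $O(q^2)$ vertices over
$$\mathcal R=\mathcal O_F/\mathfrak p\times\mathcal O_F/v.$$
By Claim 5, only $O(q^{7/2})$ paths of length two have non-separated ends. Lemma 5 gives a subring $S\ni1$ of size $\lessapprox q$.

Claim 5 also shows that $\gtrsim q^{1/2}$ shadows occur. So the residue characteristic of $v$ is $\gtrsim q^{1/(4d)}$. If it differed from $q$, the subring generated by $1$ would be too large. Hence $v\mid q$, and $S$ is the diagonal copy of $\mathbb F_q$.

Thus $\gtrapprox N^3$ points reduce into a projective image of $\mathbb P^2(S)$. For five of them in general position modulo $\mathfrak p$, the ring $\mathbb Z_{(q)}[\xi,\zeta]$ maps into $S$, whereas $\mathcal O_F$ maps onto $\mathcal R$. By Lemma 6, almost all these tuples are non-generic. The field $F$ has finitely many subfields, so fixing the first four points contradicts (M). ∎

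## 8. Sharp bounds on heights

Let $E$ now be a regular subconfiguration of the flags joining $X_a$ to $Y_b$, for $ab\in G$. By (B2) and (b), each nonempty block has $\asymp k^3$ points and lines and $\asymp k^4$ flags.

Rescale the infinite norms so that $\prod_v\|e_1\wedge e_2\wedge e_3\|_v=1$ for the standard basis. Put $h(x)=\sum_v\log\|x\|_v$, and likewise for lines. For distinct $x,x'\in\ell$, the product formula gives
$$\sum_v\lambda_v(x,x')=h(x)+h(x')-h(\ell).\tag{5}$$

Probabilities refer to a uniform flag $(x,\ell)\in E$. Let $\alpha_v=\mathbb E\lambda_v(x,x')$, where $x'$ is a uniform other neighbour of $\ell$. Define $\beta_v=\mathbb E\lambda_v(\ell,\ell')$ dually. A *fibre pair* $(x,x')$ is obtained by instead choosing $x'$ uniformly among the other points of the same fibre.

**Lemma 10.** *There are constants $g_v\ge0$, independent of $N$ and zero for all but finitely many $v$, such that for every $v\ne\mathfrak p$ a fibre pair satisfies*
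$$\mathbb E\lambda_v(x,x')\lesssim\frac{\alpha_v+\beta_v}k+g_v.$$
*The same holds for fibre pairs of lines. The $g_v$ may depend on $k$.*

*Proof.* Choose the $g_v$ so that the following statements and their duals hold. The first two refer to the standard norms.

- Distinct points of a model have distance at least $e^{-g_v}$.
- The points of a model at distance less than $e^{-g_v}$ from any given $F_v$-line are collinear.
- Any distance smaller than $e^{-g_v}$ is at most $r_0$.

As there are finitely many models, $g_v=0$ works for all but finitely many $v$.

Fix $v$. Transport to each block the standard norm of its model. By the singular value decomposition, or the elementary divisor theorem, some basis is orthonormal for the model norm and orthogonal for $\|\cdot\|_v$. Its $\|\cdot\|_v$-lengths are proportional to
$$1,\quad e^{-s_1},\quad e^{-s_1-s_2},\qquad s_1,s_2\ge0.$$
Regard $s_1,s_2$ as functions of the flag. Distinct points of the block, and distinct lines, satisfy
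$$\lambda_v\le g_v+2(s_1+s_2).\tag{6}$$

A unit vector for the model norm whose first coordinate has absolute value at least $e^{-g_v}$ lies within $d_v$-distance $e^{g_v-s_1}$ of the first basis point. The other points of the block are collinear. There are only $O(k^2)$ of them, since the block has $O(k^3)$ lines and degrees $\asymp k$.

Fix $u>g_v$. Partition the plane into cells of diameter at most $e^{-u}$, so that each ball of radius $e^{-u}$ meets $O(1)$ cells. For finite $v$, use the balls themselves. Let $U$ range over the sets of points of $E$ that lie in one cell and in one class modulo $\mathfrak p$. By Proposition 9, $|U|\lesssim kN$.

A block with $s_1\ge u+g_v$ has $\gtrsim k^3$ points in some $U$. From now on consider only sets with $|U|\gtrsim k^3$. If $m$ blocks each have $\gtrsim k^3$ points in $U$, then (1) gives
$$mk^4\lesssim(|U|mk^3)^{2/3}+|U|+mk^3,$$
so $m\lesssim|U|^2/k^6$. Hence
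$$\mathbb P(s_1\ge u+g_v)\lesssim\frac1{k^2N^4}\sum_U|U|^2.\tag{7}$$

Call a flag *isolated* if $u>g_v+2(s_1+s_2)$. By (6), its point is at distance greater than $e^{-u}$ from all other points of its fibre. The sets $U$ at which most flags are not isolated contain $\lesssim N^3\,\mathbb P(\text{not isolated})$ points in total. Their contribution to (7) is $\lesssim\mathbb P(\text{not isolated})/k$.

Consider any other $U$. There are $\gtrsim|U|Nk$ paths $x_1,\ell_1,x$ within a fibre such that $x_1\in U$ and $(x_1,\ell_1)$ is isolated. They end at $O(k^2N)$ points $x$, on average $\gtrsim k^2$ times each. By Cauchy–Schwarz there are $\gtrsim|U|^2N$ pairs of distinct such paths, $x_1,\ell_1,x$ and $x_2,\ell_2,x$.

Isolation implies that $\ell_1\ne\ell_2$, and that $\ell_2$ determines $x_2\in U$. Since $d_v(x_1,\ell_2)\le d_v(x_1,x_2)\le e^{-u}$, identity (4) gives
$$\lambda_v(x_1,x)<u\le\lambda_v(x_1,x)+\lambda_v(\ell_1,\ell_2).\tag{8}$$
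Let $W(u)$ count all paths $x_1,\ell_1,x,\ell_2$ that satisfy (8) and have $x_1,x$ in one fibre. We have proved
$$\mathbb P(s_1\ge u+g_v)\lesssim\frac{W(u)}{k^2N^5}+\frac1k\,\mathbb P\big(g_v+2(s_1+s_2)\ge u\big).$$

Each path $\ell_1,x,\ell_2$ has $O(k)$ extensions $x_1$. For each of them, (8) confines $u$ to an interval of length $\lambda_v(\ell_1,\ell_2)$. Thus $\int W(u)\,du\lesssim kN^5\beta_v$. Integrating over $u>g_v$ gives
$$\mathbb Es_1\lesssim g_v+\frac{\beta_v+\mathbb E(s_1+s_2)}k.$$
The dual argument bounds $\mathbb Es_2$ in the same way, with $\alpha_v$ in place of $\beta_v$. Add the two bounds, absorb the term $\mathbb E(s_1+s_2)/k$, and apply (6). ∎

**Proposition 11.** *For a suitable fixed $k$, there are $\gtrsim N^4$ flags of $E$ with $h(x)=\log N+O_k(1)$ and $h(\ell)=\log N+O_k(1)$.*

*Proof.* Put $e=h-\log N$, $e^+=\max(e,0)$ and
$$T=\log k+\mathbb E\big(e^+(x)+e^+(\ell)\big).$$
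We show that $T$ is bounded.

*The larger sieve.* Take $m\gtrsim N$ distinct points on a line. Modulo a finite place $v$ they occupy at most $q_v+1$ classes. So a random pair of distinct points is congruent with probability at least $1/(q_v+1)-1/m$. The estimates of Mertens and Chebyshev for $F$ give, for $Z\ge1$,
$$\sum_{Z<q_v\le N}\mathbb E\lambda_v\ge\log N-\log Z-O(1).\tag{9}$$

Let $K$ be a large constant, independent of $k$. Call $v$ *small* if it is infinite or $q_v\le e^{KT}$. By (5) and its dual,
$$\sum_v(\alpha_v+\beta_v)=\mathbb E\big(h(x)+h(\ell)\big)\le2\log N+T.$$
Subtracting (9) and its dual gives
$$\sum_{v\text{ small}}(\alpha_v+\beta_v)\lesssim KT.\tag{10}$$

*Most vertices.* A fibre pair is congruent modulo $\mathfrak p$, so
$$\Delta:=\sum_v\lambda_v(x,x')-\log q=e(x)+e(x')-e(\ell)+\log(N/q)$$
is nonnegative. The means of $\Delta$ and of its dual sum to at most $2T$. So $\Delta\le KT$ with probability at least $1-2/K$. By Step 2, the pair is congruent modulo $\mathfrak p^2$ with probability $o(1)$.

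Outside these exceptional events, $\Delta$ is the sum of $\lambda_v(x,x')$ over the small places $v\ne\mathfrak p$. Lemma 10, (10) and Markov's inequality show that, with probability $1-O(1/K)$,
$$|e(x)+e(x')-e(\ell)|\lesssim K^2T/k+O_{k,K}(1).$$

Applying this to the three pairs of a random triple in a fibre bounds $|2e(x)-e(\ell)|$. The dual argument bounds $|2e(\ell)-e(x)|$. Hence all but $O(N^3/K)$ vertices satisfy
$$|e|\le T_0,\qquad\text{where }T_0=O(K^2T/k)+O_{k,K}(1).\tag{11}$$

*The remaining vertices.* Let $f(t)N^3$ be the number of vertices with $e>t$. Suppose half the neighbours of a vertex have $e\le t$. Then (5), and (9) with $Z=1$, show that the vertex has $e\le2t+C_0$ for a constant $C_0$. So (a) gives
$$f(2t+C_0)\lesssim f(t)^2+f(t)/N.$$

By (11) we can fix $K$, independently of $k$, so that $f(2t+C_0)\le f(t)/4$ for all $t\ge T_0$. Then $\int_0^\infty f\lesssim T_0+1$, and therefore
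$$T\lesssim K^2T/k+O_k(1).$$
Finally fix $k$ large enough. Then $T=O_k(1)$, and (11) proves the proposition. ∎

## 9. Proofs of the main theorems

Now $k$ is fixed and constants may depend on it. Keep only the flags given by Proposition 11. Put
$$\Lambda=\{x\in F^3:\|x\|_v\le1\text{ for all finite }v\}.$$
By Minkowski's theorem for fractional ideals, every point has a representative in $\Lambda$ of norm $\lesssim e^{h(x)/d}$ at each infinite place. The same holds for lines with the dual norms. Fix such representatives.

### Proof of Theorem 1

The statement is trivial for bounded $n$. As in Theorem 8, it suffices to prove the conclusion along a subsequence of any given sequence, with $N=n^{1/3}\to\infty$.

The adelic form of Minkowski's second theorem [BV] gives a basis $u_1,u_2,u_3$ of $F^3$ with $\sum h(u_i)\le O(1)$. Hadamard's inequality gives $\sum h(u_i)\ge0$. So we can choose $t_i\asymp e^{-h(u_i)}$ with $t_1t_2t_3=1$. Scale the $u_i$ as above.

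The numbers $D_v=\|e_1\wedge e_2\wedge e_3\|_v$ have product $1$. So there is $\kappa\in F^\times$ with $|\kappa|_v\le D_v$ at finite places and $|\kappa|_v\lesssim D_v$ at infinite places. With indices modulo $3$, take new coordinates
$$x_i=\kappa\det(x,u_{i+1},u_{i+2}),\qquad\ell_i=\ell\cdot u_i.$$
This is a projective change of coordinates, because $\sum x_i\ell_i=\kappa\det(u_1,u_2,u_3)\,\ell\cdot x$.

The bounds at each place give $x_i\in\mathcal O_F(CNt_i)$ and $\ell_i\in\mathcal O_F(CN/t_i)$ for a constant $C$. If $CNt_i<1$, then $x_i=0$ for all our points. This is impossible, as collinear points carry only $O(N^3)$ flags. Dually, $CN/t_i\ge1$. So our $\gtrsim N^4$ flags lie in $\Sigma(F,CN,t)$. ∎

### Proof of Theorem 2

If $\mathcal C$ has no rational realization, the integer grid examples avoid it and have $\gtrsim n^{4/3}$ incidences.

For the converse, let $\mathcal G_m$ consist of the lines $Y=jX+j'$ and the points $(i,ij+j')$, where $0\le i,j,j'\le m$. Every rational configuration is projectively equivalent to part of some $\mathcal G_m$. To see this, add lines so that each point lies on one, and make the configuration affine with no vertical lines. Then translate, shear and clear denominators. So it suffices to show that the flags of Proposition 11 contain a projective copy of $\mathcal G_m$, for each fixed $m$ and large $N$.

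We use the following form of the multidimensional Szemerédi theorem [FK].

**(Sz)** *Let $V$ be the set of lattice points in a symmetric convex body of fixed dimension, and let $\Omega\subset V^p$ have density at least $\delta$. If $|V|$ is large in terms of $\delta,m,p$, then $\Omega$ contains a translate of $\{0,w,\dots,mw\}^p$ for some $w\ne0$.*

Indeed, by pigeonholing, the body contains $Mw_0$ for a nonzero lattice vector $w_0$, where $M\to\infty$ as $|V|\to\infty$. Doubling the body multiplies its number of lattice points by $O(1)$. So $\Omega$ has density $\gtrsim\delta$ in some translate of $\{0,w_0,\dots,Mw_0\}^p$, and [FK] applies.

Let $L$ be a new large constant, on which implied constants do not depend. Reduce $\Lambda$ modulo a prime of norm $q'\asymp N/L$. Each line has at most $q'+1$ fibres for this reduction, so $\gtrsim N^4$ flags lie in fibres with $\gtrsim L$ points. Some residue point $a$ accounts for $\gtrsim L^2N^2$ of these flags.

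Let $\Lambda_a\subset\Lambda$ consist of the vectors that reduce to a multiple of $a$. It has index $q'^2$. Let $V$ be the set of its vectors of norm at most $CN^{1/d}$ at all infinite places, for a large constant $C$. It contains our representatives of the points over $a$.

If the lattice points in a symmetric convex body span the space, their number is $O(\text{volume}/\text{covolume})$. Our points over $a$ are not collinear, and each of our fibres has at least two points. Multiplying representatives by an integral basis of $F$ shows that the spanning condition holds for $V$. It also holds for the section $V\cap\ell$ by the two-dimensional $F$-subspace belonging to any of these fibres. Therefore
$$|V|\lesssim N^3/q'^2\asymp L^2N,\qquad|V\cap\ell|\lesssim N^2e^{-h(\ell)}/q'\asymp L.$$

So there are $\gtrsim LN^2$ such lines, and each fibre has density $\gtrsim1$ in $V\cap\ell$. Fix $L$ large enough for (Sz) with $p=1$. For each of these lines choose one pair $(x,y)$ such that $x,x+y,\dots,x+my$ represent distinct points of its fibre.

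The chosen pairs have density $\gtrsim L^{-3}$ among the pairs of lattice points of the doubled body. By (Sz) with $p=2$, there are $x$, $y$ and $w\ne0$ such that $(x+j'w,\,y+jw)$ is a chosen pair for all $0\le j,j'\le m$. Different chosen pairs span different lines, so $x,y,w$ are linearly independent. In this basis our configuration contains the points $[1:i:ij+j']$ and the lines $Y=jX+j'$. This is a projective copy of $\mathcal G_m$. ∎
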